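\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A linear proof of the $l^2$ Decoupling Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the $l^2$ Decoupling Theorem of Bourgain and Demeter, in all dimensions, for all exponents and for all compact $C^2$ hypersurfaces with positive definite second fundamental form. It uses no multilinear estimate, no wave packet decomposition and no interpolation. A convex function attaches hyperplanes to the set where the function under study is large. Waves tangent to these hyperplanes are decoupled by induction on the dimension. The others are decoupled by $L^2$ orthogonality, at a scale that is found by counting cubes.
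\end{abstract}
\maketitle

\section{The Decoupling Theorem}

Fix $n\ge 2$ and a compact piece $S$ of a $C^2$ hypersurface in $\R^n$ whose second fundamental form is positive definite. By the \emph{spectrum} of a function we mean the support of its Fourier transform. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$, $p$, $\epsilon$, $S$ and the curvature bound $\Lambda$ of Section \ref{s:norms}, but never on scales or functions.

For $0<\delta<1$, let $\cP_\delta$ be a cover of the $\delta$ neighborhood of $S$ by the usual $\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$ caps $\theta$. We only need three of its properties: each $\theta$ has diameter $O(\delta^{1/2})$, each $\theta$ lies in the $O(\delta)$ neighborhood of $S$, and each ball of radius $\delta^{1/2}$ meets $O(1)$ caps. Put
$$\gamma=\gamma_n(p)=\max\Big\{0,\ \frac{n-1}{2}-\frac{n+1}{p}\Big\}.$$

\begin{theorem}[Bourgain, Demeter, \cite{BD}]
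\label{main}
Let $2\le p\le\infty$ and $f=\sum_{\theta\in\cP_\delta}f_\theta$, where $f_\theta\in L^p(\R^n)$ has spectrum in $\theta$. Then for each $\epsilon>0$
$$\|f\|_p\lesssim \delta^{-\frac\gamma2-\epsilon}\Big(\sum_{\theta\in\cP_\delta}\|f_\theta\|_p^2\Big)^{1/2}.$$
\end{theorem}

When $p\ge\frac{2(n+1)}{n-1}$ the factor is $\delta^{-\frac{n-1}4+\frac{n+1}{2p}-\epsilon}$, and this is Theorem 1.1 of \cite{BD}. There $f_\theta$ is the Fourier restriction of $f$ to $\theta$. If the caps overlap, a smooth partition of unity gives $f=\sum f_\theta*k_\theta$ with $\|k_\theta\|_1\lesssim1$, and Theorem \ref{main} is applied to this sum.

Inequalities of this kind originate with Wolff \cite{Wo}, and partial ranges of $p$ were obtained in \cite{GS} and \cite{Bo}. The argument of \cite{BD} was streamlined in \cite{BD2}. Guth recast it in terms of superlevel sets, wave packets and a good scale, see \cite{Gu2} and the exposition in \cite{BCLP}. In general dimension these proofs share one design. The method of Bourgain and Guth \cite{BG} reduces the problem to an $n$-linear one. That problem is then solved by applying the multilinear restriction or Kakeya theorem of \cite{BCT} at many scales.

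Other proofs are available in low dimensions. For the parabola see \cite{Li}, \cite{GLYZ} and \cite{GMW}. For the paraboloid in $\R^3$ see \cite{DW} and the elementary proof in \cite{OR}, which loses only a logarithm. These arguments work with the even exponents $6$ and $4$, and do not cover $n\ge4$. The preprint \cite{Loss} concerns the removal of $\delta^{-\epsilon}$ in the subcritical range, a finer question that we do not address.

The proof given here is linear from beginning to end. It has no multilinear decoupling constants, and so it needs neither their equivalence with the linear ones nor the iteration that estimates them. It also treats every $p$ and every $S$ directly, with no interpolation and no approximation by paraboloids. Nothing is quoted beyond calculus, Plancherel's theorem and the inequalities of H\"older and Minkowski.

Here is the idea. We wish to estimate $f$ on a union $X$ of small cubes. Suppose that each cube of side $R$ which meets $X$ contains about $N(R)$ of them. Lemma \ref{planes} attaches a hyperplane to each of $N$ given unit cubes, so that a line spends length $O(N^{1/n})$ in the cubes whose hyperplanes it crosses transversally. We apply it to $X$ at the scales $R,R^2,R^4,\dots$. The waves that are tangent to one of the hyperplanes decouple by the theorem in $\R^{n-1}$. For the remaining waves, orthogonality gives the desired decoupling into caps of diameter $1/R$, with the loss of a power of
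$$\frac{N(R^2)}{N(R)^2}.$$
Since $1\le N(R)\le R^n$, this ratio is at most $R^\epsilon$ at one of boundedly many scales. Both the hyperplanes and the scale are determined by $X$ alone.

Several ingredients are borrowed. Parabolic rescaling, the scales $R,R^2,R^4,\dots$ and the use of lower dimensional decoupling on a cylinder are taken from \cite{BG}, \cite{Bo} and \cite{BD}. Working with level sets and looking for one good scale is Guth's point of view, and his argument is the closest to ours. Inequality \eqref{step} below is a linear counterpart of the passage from Kakeya to restriction estimates in \cite{BCT}.

The Kakeya-type information is contained in Lemma \ref{planes}, which is proved in full. It is a dual relative of the endpoint multilinear Kakeya inequality, close to the planiness estimates of \cite{Gu1} and to the tangent fields of \cite{ACP}. The convex function in its proof comes from the classical variational construction of semi-discrete optimal transport \cite{AHA}. Transport potentials have been used for related estimates by Serre \cite{Se}, and recently in endpoint multilinear Kakeya and restriction theory, see \cite{KBL} and the references there. What we believe to be new is the linear deduction of decoupling from such a lemma, in Section \ref{s:proof}.

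Sections \ref{s:norms} and \ref{s:resc} collect standard facts, and Section \ref{s:tt} contains the two geometric lemmas. The theorem is proved for graphs in Section \ref{s:proof} and transferred to $S$ in Section \ref{s:ext}.

\section{Norms, weights and averages along lines}
\label{s:norms}

Until Section \ref{s:ext} we fix $2\le p<\infty$ and $\Lambda\ge1$. Let $\cG_n$ be the class of $C^2$ functions $\phi:\R^{n-1}\to\R$ such that
$$\Lambda^{-1}|u|^2\le D^2\phi(\xi)[u,u]\le\Lambda|u|^2\qquad\text{for all }\xi,u\in\R^{n-1}.$$
We say that $\phi$ is \emph{normalized} if $\nabla\phi(0)=0$. The unit normal to the graph, in the direction of $(-\nabla\phi(\xi),1)$, is denoted by $v(\xi)$. The caps of the graph are the sets
$$\theta_\phi(a,r)=\{(\xi,\lambda)\in\R^{n-1}\times\R:\ |\xi-a|\le r,\ |\lambda-\phi(\xi)|\le r^2\}.$$

The scales $K,L,R$ will be powers of $2$, at least $1$. On the frequency side, $\cC_R$ is the partition of $[0,1)^{n-1}$ into half-open dyadic cubes of side $1/R$. On the spatial side, $\cQ_R$ is the partition of $\R^n$ into half-open dyadic cubes of side $R$. Given a finite sum $f=\sum_af_a$ of Schwartz functions indexed by points $a\in[0,1)^{n-1}$, we write
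$$f_\tau=\sum_{a\in\tau}f_a,\qquad \|f\|_{p,R}=\Big(\sum_{\tau\in\cC_R}\|f_\tau\|_p^2\Big)^{1/2}.$$

Fix a Schwartz function $\eta$ with spectrum in the unit ball and with $|\eta|\ge1$ on $[-1,1]^n$. For $Q\in\cQ_L$ with center $z_Q$ let $\eta_Q(x)=\eta((x-z_Q)/L)$. We always decompose $\eta_Qf$ as $\sum_a\eta_Qf_a$, so that each spectrum is enlarged by at most $1/L$. Since $\sum_Q|\eta_Q|^p\lesssim1$, Minkowski's inequality in $l^{p/2}$ gives
\begin{equation}
\label{loc}
\sum_{Q\in\cQ_L}\|\eta_Qf\|_{p,R}^p\lesssim\|f\|_{p,R}^p.
\end{equation}

Let $\phi\in\cG_n$ be normalized. For $\tau\in\cC_R$ let $\Sigma_\tau$ be the closed $3R^{-2}$ neighborhood of the graph of $\phi$ over $\tau$. The $1/R$ neighborhoods of these sets have bounded overlap. By Taylor's formula, for each $b\in\tau$ we have $\Sigma_\tau\subset\theta_\phi(b,O(1/R))$, and $\zeta\cdot v(b)$ stays in an interval of length $O(R^{-2})$ as $\zeta$ ranges over $\Sigma_\tau$.

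We use a single family of weights,
$$w_R(x)=R^{-n}(1+|x|/R)^{-n-1}.$$
They satisfy $\int w_R\sim1$, $w_R(x+y)\sim w_R(x)$ for $|y|\lesssim R$, and $w_R*w_L\lesssim w_L$ for $R\le L$.

\begin{lemma}[Local orthogonality]
\label{orth}
Let $F=\sum_{\tau\in\cC_R}F_\tau$, where $F_\tau$ is a Schwartz function with spectrum in $\Sigma_\tau$. Then
\begin{equation}
\label{orth1}
|F|^2*w_R\lesssim\sum_\tau|F_\tau|^2*w_R,
\end{equation}
and for each $Q\in\cQ_R$
\begin{equation}
\label{orth2}
\sup_Q|F|^2\lesssim\sum_\tau\int_Q|F_\tau|^2*w_R.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $x$, the spectra of the functions $y\mapsto\eta((x-y)/R)F_\tau(y)$ have bounded overlap. Plancherel's theorem therefore gives \eqref{orth1} with $\rho=R^{-n}|\eta(\cdot/R)|^2$ in place of $w_R$. Convolve with $w_R$ and use $\rho*w_R\sim w_R$.

The spectrum of $F$ has diameter $O(1)$, so $F=F*k$ for some $k$ with $|k|\lesssim w_1$. Hence $|F|^2\lesssim|F|^2*w_1\le R^n|F|^2*w_R$. The values of $|F|^2*w_R$ on $Q$ are comparable to each other, so \eqref{orth2} follows from \eqref{orth1}.
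\end{proof}

The next lemma takes the place of wave packets.

\begin{lemma}[Averages along lines]
\label{lines}
Let $b\in\tau\in\cC_R$ and let $F$ be a Schwartz function with spectrum in $\Sigma_\tau$. Let $B\in\cQ_{R^2}$, and assume that the measurable set $Y\subset B$ meets each line parallel to $v(b)$ in length at most $\kappa R^2$. Then for $s=2$ and for $s=p$
$$\int_Y|F|^s*w_R\lesssim\kappa\int_B|F|^s*w_{R^2}.$$
\end{lemma}

\begin{proof}
Write $v=v(b)$ and $\omega(t)=R^{-2}(1+|t|/R^2)^{-n-1}$. There is a function $k$ on $\R$ with $|k|\lesssim\omega$ and $\widehat k(\zeta\cdot v)=1$ for $\zeta\in\Sigma_\tau$. Thus $F(x)=\int F(x-tv)k(t)\,dt$. Applying H\"older's inequality and convolving with $w_R$, we find that $G=|F|^s*w_R$ satisfies $G(x)\lesssim\int G(x-tv)\omega(t)\,dt$. Consequently
$$\int_YG\lesssim\int_{\R^n}G(z)\int_\R1_Y(z+tv)\,\omega(t)\,dt\,dz.$$
If $z+tv\in Y$ then $|t|\ge\dist(z,B)$. So the inner integral is at most
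$$\kappa\big(1+\dist(z,B)/R^2\big)^{-n-1}\lesssim\kappa\,(1_B*w_{R^2})(z).$$
It remains to use $w_R*w_{R^2}\lesssim w_{R^2}$.
\end{proof}

\section{Rescaling of graphs}
\label{s:resc}

\begin{definition}
An $r$-sum for $\phi\in\cG_n$ is a sum $f=\sum_af_a$ over an $r$-separated set of points $a\in[0,1)^{n-1}$, where $f_a$ is a Schwartz function with spectrum in $\theta_\phi(a,r)$. We let $D_n(r)$ be the least constant for which
$$\|f\|_p\le D_n(r)\Big(\sum_a\|f_a\|_p^2\Big)^{1/2}$$
holds for all $\phi\in\cG_n$ and all $r$-sums for $\phi$.
\end{definition}

The Cauchy--Schwarz inequality gives $D_n(r)\lesssim r^{-\frac{n-1}2}$ for $r\le1$. Our goal is the following form of Theorem \ref{main}.

\begin{theorem}
\label{graph}
For each $\epsilon>0$ and $0<r\le1$ we have $D_n(r)\lesssim r^{-\gamma_n(p)-\epsilon}$.
\end{theorem}

\begin{remark}
\label{flex}
Once Theorem \ref{graph} is known in some dimension, the same bound holds in that dimension under looser assumptions. It is enough that the points $a$, counted with repetitions, lie in a ball of radius $O(1)$, that each ball of radius $r$ contains $O(1)$ of them, and that $f_a$ has spectrum in $\theta_\phi(a,Cr)$ with $C=O(1)$. Indeed, the points split into $O(1)$ groups, each $Cr$-separated and contained in a translate of $[0,1)^{n-1}$, and $\cG_n$ is translation invariant. If $Cr>1$ there are only $O(1)$ terms.
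\end{remark}

An invertible affine change of the frequency variables multiplies the $L^p$ norms of all functions by the same number, so it preserves decoupling inequalities. In particular we may rotate $\xi$, and we may subtract a linear function from $\phi$. Thus we can assume that $\phi$ is normalized whenever this is convenient.

\begin{proposition}
\label{resc}
If $Rr\le1$, each $r$-sum satisfies $\|f\|_{p,R}\le D_n(Rr)(\sum_a\|f_a\|_p^2)^{1/2}$.
\end{proposition}

\begin{proof}
Let $\tau=b+[0,1/R)^{n-1}$. The function $\phi_\tau(\xi)=R^2\phi(b+\xi/R)$ belongs to $\cG_n$, and the map $(\xi,\lambda)\mapsto(R(\xi-b),R^2\lambda)$ sends $\theta_\phi(a,r)$ onto $\theta_{\phi_\tau}(R(a-b),Rr)$. It therefore turns $f_\tau$ into an $Rr$-sum, and $\|f_\tau\|_p^2\le D_n(Rr)^2\sum_{a\in\tau}\|f_a\|_p^2$. Now sum over $\tau\in\cC_R$.
\end{proof}

\section{Tangent versus transverse directions}
\label{s:tt}

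We begin by attaching a hyperplane $e_Q^\perp$ to each cube $Q$ of an arbitrary finite collection.

\begin{lemma}
\label{planes}
Let $X\subset\cQ_R$ consist of $N$ cubes. There are unit vectors $e_Q$, $Q\in X$, such that for each $K\ge1$ and each line $\ell$ with unit direction $v$
$$\sum_{Q\in X:\ |v\cdot e_Q|\ge1/K}\operatorname{length}(\ell\cap Q)\lesssim K^2N^{1/n}R.$$
\end{lemma}

\begin{proof}
We may take $R=1$. We construct a convex Lipschitz function whose slope varies by at least $N^{-1/n}$ on each cube. A line can then collect only a bounded amount of this variation.

Let $z_Q$ be the center of $Q$. For $c=(c_Q)\in\R^X$ with $\sum c_Q=0$, put
$$U_c(y)=\max_{Q\in X}\,(z_Q\cdot y-c_Q),\qquad J(c)=\int_{[0,1]^n}U_c(y)\,dy.$$
The function $J$ is continuous. It tends to infinity with $|c|$, because $\max_Q(-c_Q)$ does. Fix a minimizer $c$, and let $E_Q$ be the set of those $y\in[0,1]^n$ for which $Q$ attains the maximum defining $U_c(y)$. Since the $z_Q$ are distinct, almost every $y$ lies in exactly one $E_Q$. If we add $t$ to $c_Q$ and subtract $t$ from $c_{Q'}$, dominated convergence shows that the derivative of $J$ at $t=0$ is $|E_{Q'}|-|E_Q|$. This must vanish, so $|E_Q|=1/N$ for all $Q$.

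The function
$$\psi(x)=\max_{y\in[0,1]^n}\big(x\cdot y-U_c(y)\big)$$
is convex and $\sqrt n$-Lipschitz on $\R^n$. Call $y$ a \emph{slope at} $x$ if it attains this maximum. In that case
\begin{equation}
\label{slope}
\psi(x')\ge\psi(x)+y\cdot(x'-x)\qquad\text{for all }x'\in\R^n.
\end{equation}
We have $z_Q\cdot y-U_c(y)\le c_Q$ for all $y$, with equality on $E_Q$. So each $y\in E_Q$ is a slope at $z_Q$. The compact set of all slopes at points of $\overline Q$ thus has measure at least $1/N$, and hence diameter $d_Q\ge N^{-1/n}$. Choose slopes $y_\pm$ at points $x_\pm\in\overline Q$ with $|y_+-y_-|=d_Q$, and define
$$e_Q=(y_+-y_-)/d_Q.$$

Let $x\in Q$, let $y$ be a slope at $x$, and let $u\in\R^n$. Using \eqref{slope} first at $x_\pm$ and then at $x$, we get
$$\psi(x\pm u)\ge\psi(x)+(y-y_\pm)\cdot(x_\pm-x)\pm y_\pm\cdot u\ge\psi(x)-\sqrt n\,d_Q\pm y_\pm\cdot u.$$
Add these two inequalities. As $u$ may be replaced with $-u$, the result is
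$$\psi(x+u)+\psi(x-u)-2\psi(x)\ge d_Q\big(|u\cdot e_Q|-2\sqrt n\big),\qquad x\in Q.$$

Now write $\ell=x_0+\R v$, take $u=Tv$ with $T=3\sqrt nK$, and put
$$\Delta(t)=\psi(x_0+tv)-\psi(x_0+(t-T)v).$$
The second difference $\Delta(t+T)-\Delta(t)$ is nonnegative for all $t$, by convexity. We have just seen that it is at least $N^{-1/n}$ when $x_0+tv$ lies in a cube $Q\in X$ with $|v\cdot e_Q|\ge1/K$. On the other hand $|\Delta|\le\sqrt nT$, so for every $A>0$
$$\int_{-A}^A\big(\Delta(t+T)-\Delta(t)\big)\,dt=\int_A^{A+T}\Delta-\int_{-A}^{-A+T}\Delta\le2\sqrt n\,T^2.$$
The total length in question is therefore at most $2\sqrt n\,T^2N^{1/n}$.
\end{proof}

We next deal with the directions that Lemma \ref{planes} leaves out. Let $\phi\in\cG_n$ be normalized and let $e\in\R^n$ be a unit vector.

\begin{definition}
A cube $\alpha\in\cC_K$ is tangent to $e^\perp$ if $|v(\xi_\alpha)\cdot e|<1/K$ for some $\xi_\alpha\in\alpha$.
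\end{definition}

Seen from the direction $e$, the tangent caps line up along the outline of the graph. This outline is a graph of the same class, in one dimension less.

\begin{lemma}
\label{tangent}
Assume that $n=2$, or that Theorem \ref{graph} holds in dimension $n-1$. Let $\alpha$ range over some cubes of $\cC_K$ that are tangent to $e^\perp$, and let $F_\alpha$ be Schwartz functions with spectra in $\Sigma_\alpha$. Then for each $\epsilon>0$
$$\Big\|\sum_\alpha F_\alpha\Big\|_p\lesssim K^{\gamma_n(p)+\epsilon}\Big(\sum_\alpha\|F_\alpha\|_p^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
We may assume that $K$ is large and that the sum is not empty. Writing $e=(e',e_n)$, we have $|e_n-e'\cdot\nabla\phi(\xi_\alpha)|\lesssim1/K$. Since $\nabla\phi(\xi_\alpha)=O(1)$, this forces $|e'|\gtrsim1$. Rotate $\R^{n-1}$ so that $e'$ points along the first axis, and subtract $e_n\xi_1/|e'|$ from $\phi$. In the new coordinates, $F_\alpha$ has spectrum in $\theta_\phi(\xi_\alpha,C/K)$ for some $C=O(1)$, and
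\begin{equation}
\label{crit}
|\partial_1\phi(\xi)|\lesssim1/K\qquad\text{whenever }|\xi-\xi_\alpha|\le C/K.
\end{equation}
The points $\xi_\alpha$ lie in a ball of radius $O(1)$, with $O(1)$ of them in each ball of radius $1/K$. If $n=2$, then \eqref{crit} and $\phi''\ge\Lambda^{-1}$ leave room for only $O(1)$ such points, and we are done.

Let $n\ge3$ and write $\xi=(\xi_1,\xi')$. Let $g(\xi')$ be the point where $\phi(\cdot,\xi')$ attains its minimum, and put $\tilde\phi(\xi')=\phi(g(\xi'),\xi')$. The implicit function theorem, applied to $\partial_1\phi=0$, shows that $g$ is $C^1$ with $\nabla g=-\nabla_{\xi'}\partial_1\phi/\partial_1^2\phi=O(1)$. Hence $\nabla\tilde\phi(\xi')=(\nabla_{\xi'}\phi)(g(\xi'),\xi')$ is $C^1$, and one more differentiation gives
$$D^2\tilde\phi(\xi')[u',u']=\min_{u_1\in\R}D^2\phi(g(\xi'),\xi')[(u_1,u'),(u_1,u')].$$
The right side lies between $\Lambda^{-1}|u'|^2$ and $\Lambda|u'|^2$, so $\tilde\phi\in\cG_{n-1}$.

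For $\xi$ as in \eqref{crit} we have $|\xi_1-g(\xi')|\lesssim1/K$, and so $0\le\phi(\xi)-\tilde\phi(\xi')\lesssim K^{-2}$. The first bound gives $|\xi_\alpha-\xi_\beta|\lesssim|\xi'_\alpha-\xi'_\beta|+1/K$, so each ball of radius $1/K$ contains $O(1)$ of the points $\xi_\alpha'$. The second shows that, for each fixed $x_1$, the function $F_\alpha(x_1,\cdot)$ on $\R^{n-1}$ has spectrum in $\theta_{\tilde\phi}(\xi_\alpha',O(1/K))$. By Remark \ref{flex},
$$\Big\|\sum_\alpha F_\alpha(x_1,\cdot)\Big\|_p\lesssim K^{\gamma_{n-1}(p)+\epsilon}\Big(\sum_\alpha\|F_\alpha(x_1,\cdot)\|_p^2\Big)^{1/2}.$$
Take the $L^p$ norm in $x_1$, use Minkowski's inequality, and note that $\gamma_{n-1}(p)\le\gamma_n(p)$.
\end{proof}

\section{Proof of Theorem \ref{graph}}
\label{s:proof}

We use induction on $n\ge2$, so Lemma \ref{tangent} is available. Fix $\epsilon>0$, and then an integer $m\ge1$ with
\begin{equation}
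\label{m}
\frac{3n+4m}{2^m}+\frac2m\le2\epsilon.
\end{equation}
Let $K\ge2$ be a power of $2$, to be chosen at the end. Implicit constants may depend on $m$, but not on $K$. Put
$$R_j=K^{2^j},\qquad M(f)=\max_{0\le j<2m}R_j^{\gamma+\epsilon}\|f\|_{p,R_j}.$$
Thus $R_0=K$ and $R_{j+1}=R_j^2$. The main step is an estimate of weak type.

\begin{proposition}
\label{weak}
Let $\phi\in\cG_n$ be normalized. Let $f=\sum_af_a$ be a finite sum of Schwartz functions, where $a\in[0,1)^{n-1}$ and $f_a$ has spectrum in the ball of radius $2/R_{2m}$ about $(a,\phi(a))$. Then for each finite nonempty $X\subset\cQ_{R_1}$
$$\sum_{q\in X}\|f\|_{L^p(q)}^2\lesssim(\log K)^{2m}(\#X)^{1-\frac2p}M(f)^2.$$
\end{proposition}

\begin{proof}
The hypothesis ensures that $f_\tau$ has spectrum in $\Sigma_\tau$ for $\tau\in\cC_{R_j}$, $j<2m$. It also ensures that $\eta_qf_\alpha$ has spectrum in $\Sigma_\alpha$ for $\alpha\in\cC_K$, $q\in\cQ_{R_1}$.

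\medskip
\emph{Step 1. The scale.}
For $q\in X$ and $1\le j\le2m$, count the members of $X$ inside the cube of $\cQ_{R_j}$ that contains $q$, and round this number down to a power of $2$. Sorting the cubes $q$ by the resulting sequence $(N_1,\dots,N_{2m})$ splits $X$ into $O((\log K)^{2m})$ classes. It suffices to prove, for one class $X_1$, that
\begin{equation}
\label{goal}
\sum_{q\in X_1}\|f\|_{L^p(q)}^2\lesssim(\#X)^{1-\frac2p}M(f)^2.
\end{equation}

Let $X_j$ consist of the cubes of $\cQ_{R_j}$ that contain a member of $X_1$. Each of them contains between $N_j$ and $2N_j$ members of $X$. Hence $\#X_j\le\#X/N_j$, and each cube of $X_{j+1}$ contains at most $2N_{j+1}/N_j$ cubes of $X_j$. Define
$$h_j=N_j^{1/n}/R_j,\qquad\text{so that}\quad h_1=K^{-2}\quad\text{and}\quad R_j^{-1}\le h_j\le1.$$
The numbers $\log h_j/\log R_j$ lie in $[-1,0]$. One of their $m$ increments between $j=m$ and $j=2m$ is therefore at most $1/m$. In other words, there is $k$ with $m\le k<2m$ and
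\begin{equation}
\label{good}
h_{k+1}\le R_k^{2/m}h_k^2.
\end{equation}

\medskip
\emph{Step 2. The hyperplanes.}
For each $1\le j\le k$ and each $B\in X_{j+1}$, apply Lemma \ref{planes} to the cubes of $X_j$ inside $B$. This defines $e_Q$ for all $Q\in X_1\cup\dots\cup X_k$. Each $q\in X_1$ lies in exactly $k$ of these cubes $Q$. Let $T(q)$ be the set of those $\alpha\in\cC_K$ that are tangent to at least one of the $k$ corresponding hyperplanes $e_Q^\perp$. We split
$$f=f_q^{\rm tan}+f_q^{\rm tr},\qquad f_q^{\rm tan}=\sum_{\alpha\in T(q)}f_\alpha,\qquad f_q^{\rm tr}=\sum_{\alpha\in\cC_K\setminus T(q)}f_\alpha.$$

\medskip
\emph{Step 3. The tangent part.}
Divide $T(q)$ into $k$ groups, each tangent to a single hyperplane, and apply Lemma \ref{tangent} to the functions $\eta_qf_\alpha$ in each group. We obtain
$$\|f_q^{\rm tan}\|_{L^p(q)}\le\|\eta_qf_q^{\rm tan}\|_p\lesssim K^{\gamma+\epsilon}\|\eta_qf\|_{p,K}.$$
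H\"older's inequality in $q$ and \eqref{loc} now give
\begin{equation}
\label{tan}
\sum_{q\in X_1}\|f_q^{\rm tan}\|_{L^p(q)}^2\lesssim(\#X)^{1-\frac2p}\big(K^{\gamma+\epsilon}\|f\|_{p,K}\big)^2.
\end{equation}

\medskip
\emph{Step 4. The transverse part.}
We treat one $\alpha\in\cC_K$ at a time. Let $Y_{k+1}$ be the union of the cubes of $X_{k+1}$. For $j=k,\dots,1$, let $Y_j$ be the union of those $Q\in X_j$ such that $Q\subset Y_{j+1}$ and $\alpha$ is not tangent to $e_Q^\perp$. Then $Y_1$ is the union of the cubes $q\in X_1$ with $\alpha\notin T(q)$.

Let $1\le j\le k$, $B\in X_{j+1}$ and $b\in\alpha$. Every cube $Q\in X_j$ in $Y_j$ satisfies $|v(b)\cdot e_Q|\ge1/K$. By Lemma \ref{planes}, each line parallel to $v(b)$ meets $Y_j\cap B$ in length
$$\lesssim K^2\Big(\frac{N_{j+1}}{N_j}\Big)^{1/n}R_j=K^2\,\frac{h_{j+1}}{h_j}\,R_j^2.$$
Apply Lemma \ref{lines} and sum over the cubes $B\subset Y_{j+1}$. For $s\in\{2,p\}$ and for each $\tau\in\cC_{R_j}$ with $\tau\subset\alpha$, this yields
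\begin{equation}
\label{step}
\int_{Y_j}|f_\tau|^s*w_{R_j}\lesssim K^2\,\frac{h_{j+1}}{h_j}\int_{Y_{j+1}}|f_\tau|^s*w_{R_{j+1}}.
\end{equation}

We use \eqref{step} with $s=2$ below the scale $R_k$, and with $s=p$ at that scale. Put
$$I_j=\sum_{\tau\in\cC_{R_j},\ \tau\subset\alpha}\int_{Y_j}|f_\tau|^2*w_{R_j}.$$
For $j<k$, \eqref{step} followed by \eqref{orth1} shows that $I_j\lesssim K^2(h_{j+1}/h_j)I_{j+1}$. The product telescopes, and since $h_1=K^{-2}$ we get
\begin{equation}
\label{I1}
I_1\lesssim K^{2k}h_kI_k.
\end{equation}
Next, $|Y_k|\le R_k^n\,\#X/N_k=h_k^{-n}\#X$. For $\tau\in\cC_{R_k}$ inside $\alpha$, H\"older's inequality, \eqref{step} and \eqref{good} give
\begin{align*}
\int_{Y_k}|f_\tau|^2*w_{R_k}&\lesssim|Y_k|^{1-\frac2p}\Big(\int_{Y_k}|f_\tau|^p*w_{R_k}\Big)^{\frac2p}\\
&\lesssim\big(h_k^{-n}\#X\big)^{1-\frac2p}\big(K^2R_k^{2/m}h_k\big)^{\frac2p}\|f_\tau\|_p^2.
\end{align*}
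Insert this in \eqref{I1}. Because $R_k^{-1}\le h_k\le1$, the powers of $h_k$ combine to
$$h_k^{\,1-n(1-\frac2p)+\frac2p}=h_k^{-2(\frac{n-1}2-\frac{n+1}p)}\le R_k^{2\gamma}.$$
Using also $2/p\le1$ and $2k+2\le4m$, we arrive at
\begin{equation}
\label{I1final}
I_1\lesssim K^{4m}R_k^{2\gamma+\frac2m}(\#X)^{1-\frac2p}\sum_{\tau\in\cC_{R_k},\ \tau\subset\alpha}\|f_\tau\|_p^2.
\end{equation}

Each $q$ has volume $K^{2n}$, so \eqref{orth2} gives
$$\sum_{q\in X_1:\ \alpha\notin T(q)}\|f_\alpha\|_{L^p(q)}^2\le K^{2n}\sum_{q\subset Y_1}\sup_q|f_\alpha|^2\lesssim K^{2n}I_1.$$
Finally, $\|f_q^{\rm tr}\|_{L^p(q)}^2\le K^{n-1}\sum_{\alpha\notin T(q)}\|f_\alpha\|_{L^p(q)}^2$ by the Cauchy--Schwarz inequality. Summing \eqref{I1final} over $\alpha$, we conclude that
\begin{equation}
\label{tr}
\sum_{q\in X_1}\|f_q^{\rm tr}\|_{L^p(q)}^2\lesssim K^{3n+4m}R_k^{2\gamma+\frac2m}(\#X)^{1-\frac2p}\|f\|_{p,R_k}^2.
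\end{equation}
Since $k\ge m$ we have $K\le R_k^{2^{-m}}$, and so $K^{3n+4m}R_k^{2/m}\le R_k^{2\epsilon}$ by \eqref{m}. Thus \eqref{tan} and \eqref{tr} prove \eqref{goal}.
\end{proof}

It remains to sum the weak type estimate and to rescale. Choose $r_0\le1/R_{2m}$ so small that, for normalized $\phi\in\cG_n$ and $a\in[0,1)^{n-1}$, the cap $\theta_\phi(a,r_0)$ lies in the ball of radius $1/R_{2m}$ about $(a,\phi(a))$. Let $f$ be an $r$-sum for a normalized $\phi$, with $r\le r_0$. Then Proposition \ref{weak} applies to $\eta_Bf$ for each $B\in\cQ_{R_{2m}}$.

List the cubes of $\cQ_{R_1}$ inside $B$ as $q_1,q_2,\dots$, so that $\|f\|_{L^p(q_i)}$ is nonincreasing. Taking $X=\{q_1,\dots,q_i\}$ and recalling that $|\eta_B|\ge1$ on $B$, we find
$$i\,\|f\|_{L^p(q_i)}^2\lesssim(\log K)^{2m}\,i^{1-\frac2p}M(\eta_Bf)^2,$$
that is, $\|f\|_{L^p(q_i)}^p\lesssim i^{-1}(\log K)^{mp}M(\eta_Bf)^p$. The sum of $i^{-1}$ over $i\le R_{2m}^n$ is $O(\log K)$. Also, $\sum_BM(\eta_Bf)^p\lesssim M(f)^p$, by \eqref{loc} applied at each of the $2m$ scales. Therefore
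$$\|f\|_p\le C(\log K)^{m+1}M(f),$$
with $C$ independent of $K$.

We now fix $K$ so large that $C(\log K)^{m+1}\le K^\epsilon$. This also fixes $r_0$. Since $K\le R_j$, Proposition \ref{resc} gives
$$D_n(r)\le\max_{0\le j<2m}R_j^{\gamma+2\epsilon}D_n(R_jr),\qquad r\le r_0.$$
Put $\Phi(r)=r^{\gamma+2\epsilon}D_n(r)$. We have shown that for each $r\le r_0$ there is $r'\in[2r,1]$ with $\Phi(r)\le\Phi(r')$. Finitely many such steps lead into $[r_0,1]$, where $\Phi$ is bounded by the Cauchy--Schwarz inequality. Hence $\Phi$ is bounded on $(0,1]$. As $\epsilon$ was arbitrary, Theorem \ref{graph} follows. \qed

\section{Extension to compact hypersurfaces}
\label{s:ext}

We deduce Theorem \ref{main}. There are $O(\delta^{-\frac{n-1}2})$ caps, so the Cauchy--Schwarz inequality settles the cases $p=\infty$ and $\delta\gtrsim1$. Assume that $p<\infty$ and that $\delta$ is small. We may also assume that the $f_\theta$ are Schwartz functions. Indeed, multiplying by $\eta(\cdot/L)$ with $L\ge\delta^{-1}$ achieves this and enlarges the caps by at most $\delta$, and we can let $L\to\infty$ afterwards.

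Near any of its points, and after a rigid motion, $S$ is contained in the graph of a $C^2$ function $h$ defined near $0$, with $D^2h(0)$ positive definite. Let $P$ be the second order Taylor polynomial of $h$ at $0$, and let $\chi\in C_c^\infty(\R^{n-1})$ equal $1$ near $0$. For small $\rho>0$, the function
$$\phi=P+\chi(\cdot/\rho)\,(h-P)$$
is defined on all of $\R^{n-1}$ and agrees with $h$ near $0$. We have $D^i(h-P)(\xi)=o(|\xi|^{2-i})$ for $i=0,1,2$, so $D^2\phi\to D^2h(0)$ uniformly as $\rho\to0$. Thus $\phi\in\cG_n$ for suitable $\rho$ and $\Lambda$. By compactness, $S$ is covered by finitely many balls $B_i$ such that, after a rigid motion, $S\cap2B_i$ lies in the graph of some $\phi_i\in\cG_n$, with one $\Lambda$ for all $i$.

Assign each $\theta\in\cP_\delta$ to a ball $B_i$ at distance $O(\delta)$ from it. For small $\delta$, the cap $\theta$ lies in the $O(\delta)$ neighborhood of $S\cap2B_i$. Hence $\theta\subset\theta_{\phi_i}(a_\theta,O(\delta^{1/2}))$ for some $a_\theta=O(1)$. For fixed $i$, each ball of radius $\delta^{1/2}$ contains $O(1)$ of the points $a_\theta$, because the corresponding caps lie in a single ball of radius $O(\delta^{1/2})$ in $\R^n$. Theorem \ref{graph} and Remark \ref{flex}, with $r=\delta^{1/2}$, therefore apply to the caps assigned to $B_i$. Summing over $i$ completes the proof of Theorem \ref{main}. \qed

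\end{document}
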